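\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb F}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{thm}{Theorem}\newtheorem{prop}{Proposition}\newtheorem{lem}{Lemma}
\theoremstyle{definition}\newtheorem{example}{Example}

\title{The Hurwitz Bound in Prime Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth projective $n$-fold of general type over an
algebraically closed field $k$, and let $G$ be a finite group of
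birational automorphisms of $X$. In characteristic zero, Hacon, McKernan
and Xu \cite{HMX} proved that $|G|\le c(n)\vol(K_X)$, extending the bounds
of Hurwitz for curves and Xiao \cite{Xi} for surfaces. In characteristic
$p$ this fails for general $G$. For $q=p^e$, the Fermat curve of degree
$q+1$ has $2g-2=q^2-q-2$ and carries a group of order $q^3(q^3+1)(q^2-1)$.
If $|G|$ is prime to $p$, Hurwitz's bound survives for curves, and a linear
bound for surfaces follows from Alexeev's work \cite{Al}. We know of no
linear bound in the literature for $n\ge3$. Even pluricanonical maps,
bounded for surfaces by Ekedahl \cite{Ek}, are treated there only for
special classes, such as Gorenstein minimal or irregular threefolds
\cite{ZL} and varieties with separable generically finite Albanese map
\cite{ZY}.

In \S\ref{final} we prove that for $|G|$ prime to $p$
$$
|G|\le r^n\vol(K_X),\qquad r=r(n,p).
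$$
More precisely, the invariant $m$-canonical forms generate the field
$k(X)^G$ for all $m\ge r$. The result is unconditional for threefolds in
every characteristic, including $2$, $3$ and $5$. For $n\ge4$ it is
conditional: it assumes resolution of singularities, in the form stated in
\S\ref{res}. We do not show that $r$ is independent of $p$.

As in characteristic zero \cite{HM,Ta,Ts,HMX}, the goal is to reach a
bounded family. We use neither Kodaira type vanishing, nor the minimal model
program, nor induction on $n$. In \S\ref{exponents} we measure invariant
forms by their leading exponents at the generic point, following
\cite{LM,AI,FL}, and differentiate them as in \cite{EKL}. If the theorem
fails, these exponents single out a family of subvarieties of bounded
degree (\S\ref{incidence}). The incidence variety of this family may be
inseparable over $X/G$, so that its members need not inherit
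pluricanonical forms. We replace it by its image under a partial Frobenius
morphism, a construction used for homogeneous incidence varieties in
\cite[\S2]{La}, and show that a bounded power of Frobenius suffices. In
\S\ref{adjunction} the iteration of Siu and P\u aun \cite{Si,Pa} shows that
the generic member of the new family has very small canonical volume. In
\S\ref{families} we show that this is impossible.

\tableofcontents

\section{Preliminaries}

The prime $p$ is fixed, and $q=p^e$ denotes a power of it. We write
$\one=(1,\dots,1)$. A variety over a field $K$ is an integral scheme of
finite type over $K$; it may be geometrically non-reduced. Dimensions of
vector spaces and degrees are taken over $K$. For a divisor $L$ on a
normal variety $Y$ we regard $H^0(L)=H^0(Y,L)$ as a subspace of the function
field.

\subsection{Resolution}\label{res}

Consider the following statement.
\begin{itemize}
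\item[$(\mathrm R_n)$] Let $Z$ be a projective variety of dimension $\le n$ over a
field $K$ of characteristic $p$ with $[K:K^p]<\infty$, and let $U\subseteq Z$ be open
and non-empty. Then there is a projective birational morphism $Y\to Z$ with
$Y$ regular. It is an isomorphism over an open subset of $U$ whose
complement in $Y$ is a simple normal crossing (snc) divisor.
\end{itemize}
Cossart and Piltant proved $(\mathrm R_3)$, see \cite[\S2, \S4]{CP1} and \cite{CP2}.
A formalized proof of resolution in characteristic $p$ has been announced
(see \cite[Remark 2]{PS}). We have not checked it, nor whether it covers
imperfect fields. From \S\ref{adjunction} on we assume $(\mathrm R_n)$.

\subsection{The trace of Frobenius}\label{trace}

Let $E$ be a field with a finite $p$-basis $y_1,\dots,y_N$, and put
$\omega=dy_1\wedge\dots\wedge dy_N$. Each $f\in E$ is uniquely a sum
$\sum y^uf_u^q$ with $0\le u_i<q$. We set $T^e(f)=f_{(q-1)\one}$. Then
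$f\omega\mapsto T^e(f)\omega$ is the iterated Cartier operator.

Suppose that $E$ is the function field of a regular variety $Y$ over $K$,
where $[K:K^p]<\infty$. Then $\Omega_{Y/\F_p}$ is locally free and
$K_Y=\dv\omega$ is a canonical divisor. For a reduced snc divisor $\Theta$,
the map $T^e$ sends $H^0(K_Y+\Theta+qL)$ into $H^0(K_Y+\Theta+L)$. The next
lemma is a standard fact on Frobenius stable sections, compare \cite{Sc}.

\begin{lem}\label{surj}
Let $Y$ be regular and projective. Suppose that either $\Theta=0$ and
$\Lambda$ is a $\mathbb Q$-divisor with snc support, or $\Lambda=0$ and
$\Theta$ is a regular reduced divisor. There is a divisor $L_0$ with the
following property. Let $L-L_0$ be nef, and let $D\ge0$ have no component in
common with $\Theta$. Then $L$ is very ample, and for infinitely many $q$
$$
T^e\bigl(H^0(K_Y+\Theta+qL-\lceil q\Lambda\rceil-D)\bigr)\supseteq
H^0(K_Y+\Theta+L-\lfloor\Lambda\rfloor).
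$$
\end{lem}

\begin{proof}
Twisting by $\lfloor\Lambda\rfloor$, we may assume $\lfloor\Lambda\rfloor=0$.
Increase $\Lambda$ slightly so that $(q_0-1)\Lambda$ is integral for some power
$q_0>1$ of $p$. For powers $q$ of $q_0$ put $N_q=qL-(q-1)\Lambda$ and
$\cM_q=\cO(K_Y+\Theta+N_q)$. After enlarging $D$ we may replace
$\lceil q\Lambda\rceil$ by $(q-1)\Lambda$.

By the usual local computation for snc pairs, the trace
$$F^e_*\cO(K_Y+\Theta-(q-1)\Lambda-D')\to\cO(K_Y+\Theta)$$
is onto for $(q,D')=(q_0,0)$, and for $(q,D')=(q_1,D)$ with $q_1$ a large
power of $q_0$. Twisting by $N_q$ gives surjections from the Frobenius
pushforwards of $\cM_{q_0q}$ and of $\cM_{q_1q}(-D)$ onto $\cM_q$. We have
$N_q=L+(q-1)(L-\Lambda)$. So if $L_0$ is sufficiently ample, Fujita vanishing
\cite{Fu} shows that the first map is onto on global sections for all $q$,
and the second for $q\gg0$. Now compose. Very ampleness follows from
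Castelnuovo--Mumford regularity.
\end{proof}

For very ample $L$ and $q\gg0$, the $q$-fold products of elements of
$H^0(L)$ span $H^0(qL)$. We use this without comment.

\section{Leading exponents}\label{exponents}

\subsection{Invariant forms}

Let $X$ and $G$ be as in the introduction, with $k$ of characteristic $p$.
Put $\tilde F=k(X)$ and $F=\tilde F^G$. Choose a separating transcendence
basis $x_1,\dots,x_n$ of $F/k$, put $dx=dx_1\wedge\dots\wedge dx_n$, and let
$$
\tilde R_j=\{f\in\tilde F\mid f\,(dx)^j\in H^0(X,\omega_X^j)\},\qquad R_j=\tilde R_j\cap F .
$$
The group $G$ preserves $\tilde R_j$. By \S\ref{trace},
$T^e(\tilde R_{qj+1})\subseteq\tilde R_{j+1}$, and likewise for $R$. Since
$K_X$ is big, taking traces and norms gives two facts. First, $R_j\ne0$ for
all $j\gg0$. Second, any finite subset of $\tilde F$ is carried into some
$\tilde R_j$ by a non-zero element of $R_j$.

Let $K$ be a second copy of $F$, regarded as a field of constants. Let
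$(\cO,\fm)$ be the local ring of $K\otimes_kF$ at the diagonal. It is regular,
with completion $K[[z_1,\dots,z_n]]$, where $z_i=1\otimes x_i-x_i\otimes1$.
Put $S_j=K\otimes R_j\subseteq\cO$. Non-zero elements of $R_j$ are units
of $\cO$.

Fix a monomial order on $\N^n$ refining the degree. For $f\ne0$, let
$\nu(f)$ be the smallest exponent occurring in $f$. Define
$$
\alpha_i=\sup\{\nu_i(f)/j\mid j\ge1,\ 0\ne f\in S_j\}.
$$
These numbers are finite, because the multiplicity of a divisor on $X_K$ is
bounded by its degree. If $x_i=f/f'$ with $f,f'\in R_j$, then
$f'z_i\in S_j$. So each unit vector $e_i$ lies in some $\nu(S_j)$, and
$\alpha_i>0$. Renumber so that $\alpha_1\ge\dots\ge\alpha_n$. Counting
exponents gives
\begin{equation}\label{box}
\dim S_j\le\prod_i(\alpha_ij+1).
\end{equation}

\subsection{Prescribing the exponent}

\begin{lem}\label{lattice}
\begin{enumerate}
\item[(a)] If $u\in\nu(S_j)$, then $u_ie_i\in\nu(S_j)$ for every $i$.
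\item[(b)] For each $\eta>0$ there is a $c$ such that $u\in\nu(S_j)$ whenever
$j\ge(1+\eta)\sum u_i/\alpha_i+c$.
\item[(c)] If $\sum(u_i+1)/\alpha_i<m-1$, then $u\in\nu(S_m)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The Hasse derivatives $\partial^{(w)}$ of $K$ with respect to $x$ act on
$S_j$ through the first factor. The operator $\partial^{(w)}$ sends $az^{u'}$
to $(-1)^{|w|}\binom{u'}{w}az^{u'-w}$ plus terms of degree larger than
$|u'|-|w|$. Take $w=u-u_ie_i$, so that $\binom uw=1$.

(b) By (a) there are $g_i\in S_{j_i}$ with $\nu(g_i)=a_ie_i$ and
$j_i/a_i\le(1+\eta)/\alpha_i$. Multiply $\prod g_i^{\lfloor u_i/a_i\rfloor}$ by
boundedly many elements with exponents $e_i$. Then adjust the degree by
an element of $R$.

(c) For $q\gg0$, part (b) gives $f\in S_{q(m-1)+1}$ with
$\nu(f)=qu+(q-1)\one$. Extend scalars to an algebraic closure $\bar K$. The
operator $a\otimes f\mapsto a^{1/q}\otimes T^ef$ acts on $\bar K[[z]]$ by
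\begin{equation}\label{cartier}
\sum a_wz^w\longmapsto\sum a_{qw+(q-1)\one}^{1/q}\,z^w .
\end{equation}
It sends $f$ to an element of $\bar K\otimes R_m$ with leading exponent $u$.
Finally, $\nu(S_m)$ is unchanged by extension of scalars.
\end{proof}

\subsection{Birationality}

The following is a version of the Seshadri criterion of \cite{MS}.

\begin{prop}\label{bir}
If $m-1>2n/\alpha_n$, then the quotients of elements of $R_m$ generate $F$.
\end{prop}

\begin{proof}
Let $F_m$ be the field they generate over $k$. By Lemma \ref{lattice}(c),
$\nu(S_m)$ contains $0,e_1,\dots,e_n$. Hence $F/F_m$ is finite and separable.
Let $x:F\to\bar K$ be the standard embedding. If $F\ne F_m$, there is an
embedding $y\ne x$ that agrees with $x$ on $F_m$. An element of $\bar K\otimes R_m$
then vanishes at $x$ if and only if it vanishes at $y$.

The points $x$ and $y$ are conjugate over $k$, so Lemma \ref{lattice} holds at
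both. Hence $\bar K\otimes R_J$ maps onto $\cO_x/\fm_x^{[q]}$ and onto
$\cO_y/\fm_y^{[q]}$ for $J=\lceil(1+\eta)nq/\alpha_n\rceil+c$. Choose
$f_1\in\bar K\otimes R_J$ generating the socle of the first ring.

If $f_1\in\fm_y^{[q]}$, put $f=f_1$. Otherwise choose
$f_2\in\bar K\otimes R_J$ such that $f_1f_2$ generates the socle at $y$. Then put
$f=f_1f_2h$, where $h$ is a fixed homogeneous element vanishing at $x$ but
not at $y$. In both cases $f$ generates the socle at one of the two points
and lies in $\fm^{[q]}$ at the other.

For small $\eta$ and large $q$, we can multiply $f$ by an element of $R$ to
reach degree $q(m-1)+1$. By \eqref{cartier}, its trace is an element of
$\bar K\otimes R_m$ that vanishes at exactly one of $x$ and $y$. This is a
contradiction.
\end{proof}

\section{The incidence variety}\label{incidence}

\subsection{A sequence of varieties}\label{seq}

We shall prove that $\alpha_n$ is bounded below in terms of $n$ and $p$ when
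$p\nmid|G|$. Suppose not, and choose a sequence of such pairs $(X,G)$, with
coordinates as above, along which $\alpha_n\to0$. We suppress the index of the
sequence and discard finitely many terms when needed. The letter $C$
denotes constants independent of the index.

Pass to a subsequence. There is then a $d$ with $0\le d<n$ such that
$\alpha_i/\alpha_n\to\infty$ for $i\le d$, and $\alpha_i\le C\alpha_n$ for $i>d$. Put
$$
v=n-d,\qquad m=\lceil4n/\alpha_n\rceil,\qquad \beta=\alpha_dm/4\quad(\text{if }d>0).
$$
Then $m\to\infty$ and $\beta\to\infty$, and Proposition \ref{bir} applies to $m$.
By Lemma \ref{lattice}(c),
\begin{equation}\label{many}
\nu(S_m)\supseteq\{e_1,\dots,e_n\}\cup\{u\in\N^d\times0\mid|u|\le\beta\}.
\end{equation}

\subsection{A subvariety of bounded degree}

Let $\fp\subset\cO$ be a prime ideal. An element of the fraction field of $\cO/\fp$
has \emph{level $j$} if it is a quotient of images of elements of $S_j$.

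\begin{prop}\label{Z}
There are a prime $\fp\subset\cO$ of height $d$ and an integer $a\le C$ with the
following properties, where $E_0$ is the fraction field of $\cO/\fp$.
\begin{enumerate}
\item[(a)] If $h_1,\dots,h_v\in E_0$ are algebraically independent over $K$, of
levels $j_1,\dots,j_v$, then $[E_0:K(h)]\le C\prod(j_i/m)$.
\item[(b)] $S_m\cap\fm^a\subseteq\fp$.
\item[(c)] The multiplicity of $\cO/\fp$ is at most $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $j$ and $g_1,\dots,g_d\in S_j$ with $\nu(g_i)=a_ie_i$ and
$a_i\ge\alpha_ij/2$. Their initial forms are a regular sequence. So
$I=(g_1,\dots,g_d)$ is a complete intersection, and $\cO/I$ has multiplicity
$\prod a_i$. For each minimal prime $\fp_\lambda$ of $I$, let $E_\lambda$ be its
residue field, $\ell_\lambda$ the length of $\cO/I$ at $\fp_\lambda$, and $\epsilon_\lambda$ the
multiplicity of $\cO/\fp_\lambda$. Then $\sum\ell_\lambda\epsilon_\lambda=\prod a_i$.

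Let $\mu_\lambda$ be the supremum of $[E_\lambda:K(h)]/\prod j_i$ over all $h$ as in
(a), and let $S_J^\lambda$ be the image of $S_J$ in $E_\lambda$. Multiply a basis of
$E_\lambda/K(h)$ by the monomials $h^b$ with $b_i\le(J-c)/vj_i$, for a suitable
constant $c$, and clear denominators. This shows
$$
\liminf_{J\to\infty}\ \dim S_J^\lambda/J^v\ge v^{-v}\mu_\lambda .
$$

Now localize $\cO$ at the union of the $\fp_\lambda$. Then $\cO/I$ becomes Artinian.
Choose a composition series of it whose factors are generated by
elements $\gamma_s$ of some $S_c$. The module $I^r/I^{r+1}$ is free over $\cO/I$ on the
$g^b$ with $|b|=r$. Hence the $g^b\gamma_s$ generate the factors of a filtration
of the localized ring. The subspace $g^b\gamma_sS_{J-c-j|b|}$ of $S_J$ maps onto
$S^\lambda_{J-c-j|b|}$ in the corresponding factor $E_\lambda$. Therefore
$$
\dim S_J\ge\sum_{|b|\le J/2j}\ \sum_\lambda\ell_\lambda\dim S^\lambda_{J-c-j|b|}.
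$$
Compare with \eqref{box} and let $J\to\infty$. We get
$$
\sum\ell_\lambda\mu_\lambda\le Cj^d\prod_{i=1}^n\alpha_i\le Cm^{-v}\sum\ell_\lambda\epsilon_\lambda .
$$
So some $\fp=\fp_\lambda$, with invariants $\mu$ and $\epsilon$, satisfies
$\mu\le C\epsilon m^{-v}$.

Suppose that $f\in S_m\cap\fm^a$ is not in $\fp$, where $a\ge1$. Let
$0\ne\sigma\in R_m$ and $h_1=f/\sigma$. By \eqref{many}, the elements of
$(S_m\cap\fm)/\sigma$ generate $\fm$. Hence general such elements $h_2,\dots,h_v$
complete $h_1$ to a system of parameters of $\cO/\fp$. Its multiplicity is
at least $a\epsilon$ and at most $[E_0:K(h)]\le\mu m^v\le C\epsilon$. So (b) holds for a
bounded $a$.

By \eqref{many} there are $f_1,\dots,f_d\in S_m$ with $\nu(f_i)=ae_i$. They lie
in $\fp$ and define a complete intersection of multiplicity $a^d$. Hence
$\epsilon\le a^d$. This gives (c), and then (a).
\end{proof}

\subsection{The partial Frobenius image}

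The field $E_0$ is a compositum of $K$ and $F$. It is the function field of an
incidence variety in $X/G\times X/G$, and it need not be separable over $F$.

\begin{example}
The tangent hyperplane to the Fermat hypersurface of degree $q+1$ at $x$ is
$\sum x_i^qy_i=0$. In dimension at least two, the resulting incidence variety is
inseparable over the second factor. Its image under
$(x,y)\mapsto(x^q,y)$ is separable over that factor.
\end{example}

The general remedy is the same (compare \cite{Kr}), and the point is that the
exponent stays bounded.

\begin{lem}\label{sep}
There is a power $Q\le C$ of $p$ such that $E=K^QF\subseteq E_0$ is separable
over $F$.
\end{lem}

\begin{proof}
Let $F^\infty$ be the perfect closure of $F$. The local $F$-algebra $\cO/\fp$ has
residue field $F$. So $(\cO/\fp)\otimes_FF^\infty$ is local, irreducible and
of the same multiplicity $\epsilon$. Its generic local ring
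$A=E_0\otimes_FF^\infty$ therefore has length at most $\epsilon$. Let $Q$ be the least
power of $p$ with $Q\ge\epsilon$. The $Q$-th power map kills the nilradical of $A$,
so $A^Q$ is a field. This field contains $K^Q$ and $F^\infty$, and hence contains
$E\otimes_FF^\infty$. So that ring is reduced.
\end{proof}

From now on the ground field is $K'=K^Q$. The extension $E/K'$ has
transcendence degree $v$. Let $B_j\subseteq E$ be the image of $K'\otimes R_j$. An
element of $E$ has level $j$ if it is a quotient of elements of $B_j$. Since
$[K:K']=Q^n$ is bounded, Proposition \ref{Z}(a) and (b) give
\begin{equation}\label{deg}
[E:K'(h_1,\dots,h_v)]\le C\prod(j_i/m),\qquad\dim B_m\le C,
\end{equation}
for algebraically independent $h_i$ of levels $j_i$.

By Proposition \ref{bir}, the quotients of $n+2$ general elements of $R_m$
generate $F$. These elements define a projective model
$$Z\subseteq\PP^{n+1}_{K'}$$
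of $E$. By \eqref{deg}, it has degree at most $C$.

The $x_i^Q$ form a separating transcendence basis of $K'/k$, and their
differentials span $\Omega_{E/F}$. Call them $t_1,\dots,t_n$, numbered so that
$t_{d+1},\dots,t_n$ is a separating transcendence basis of $E/F$. Then $x_1,\dots,x_n$
and $t_{d+1},\dots,t_n$ form a $p$-basis of $E$. It defines the form
$\omega=dx\wedge dt_{d+1}\wedge\dots\wedge dt_n$ and the operator $T^e$ on $E$.

The operator $T^e$ extends to the \'etale $E$-algebra
$\tilde E=E\otimes_F\tilde F$. Let $\tilde B_j\subseteq\tilde E$ be the image of
$K'\otimes\tilde R_j$.

\subsection{Expansion in the normal directions}

\begin{prop}\label{stable}
There are an integer $\kappa$ with $\kappa/m\to0$, and elements $c_q\in E^\times$ for
all large $q$, such that
$$
T^e(c_q\tilde B_{qj})\subseteq\tilde B_{j+\kappa}\qquad\text{for all }j.
$$
Moreover $c_q$ is a product of powers of finitely many fixed elements of
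$E^\times$, with exponents of the form $\rho q+O(1)$, $\rho\in\mathbb Q$, as $q\to\infty$.
\end{prop}

\begin{proof}
Let $\partial^{(u)}$, for $u\in\N^d$, be the Hasse derivatives of $K'$ with respect to
$t_1,\dots,t_d$. Define a ring homomorphism
$$
\theta:K'\otimes\tilde F\to\tilde E[[w_1,\dots,w_d]],\qquad
a\otimes f\mapsto\sum_u\partial^{(u)}(a)f\,w^u .
$$
Let $\fp'$ be the kernel of $K'\otimes F\to E$. By Lemma \ref{sep} and the
conormal sequence, $\theta$ identifies $E[[w]]$ with the completion of
$K'\otimes F$ at $\fp'$. Let $\nu'$ be the smallest exponent with respect to a
monomial order on $\N^d$ refining the degree.

Assume $d>0$, and let $b_i$ be the largest value of $\nu'_i$ on $K'\otimes R_m$. We
claim that $b_i\to\infty$. Put $A=\lfloor\beta\rfloor$, and let $W\subseteq K'\otimes R_m$ be
the subspace on which $\theta$ has order at least $A$. By the Zariski--Nagata
theorem, $W\subseteq\fp^{(A)}\subseteq\fm^A$. So \eqref{many} shows that $W$ has codimension
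at least $A^d/d!$. On the other hand, on the subspace $\{\nu'\ge u\}$ the
coefficient of $w^u$ is a $K'$-linear map to $B_m$. So $W$ has codimension at
most $A^{d-1}(b_i+1)\dim B_m$. The claim follows from \eqref{deg}.

Under $\theta$, the operators $\partial^{(u)}$ become Hasse derivatives in $w$. As in
Lemma \ref{lattice}(a), we obtain $g_i\in K'\otimes R_m$ with $\nu'(g_i)=b_ie_i$. For any
$d\ge0$, put
$$\kappa=\Bigl\lfloor\sum_{i\le d}m/b_i\Bigr\rfloor+2 .$$
Then $\kappa/m\to0$. Fix $0\ne\sigma\in R_m$. Every exponent $e_i$ occurs in some
$K'\otimes R_j$. So for large $q$ there is an element
$$
f_q=\gamma_q\,\sigma^{r_q}\prod g_i^{\lfloor(q-1)/b_i\rfloor}\in K'\otimes R_{q(\kappa-1)+1}
$$
with $\nu'(f_q)=(q-1)\one$, where $\gamma_q$ ranges over a finite set. Let $c_q$ be the
leading coefficient of $\theta(f_q)$. It has the stated form.

For $\phi\in K'\otimes\tilde F$, let $[\phi]$ be the coefficient of $w^{(q-1)\one}$ in
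$\theta(\phi)$. Then the image of $(T^e\otimes T^e)\phi$ in $\tilde E$ is $T^e[\phi]$. Indeed, if
$\phi=a\otimes f$ with $a=\sum t^Ia_I^q$ and $f=\sum x^Jf_J^q$, then both are equal to
$a_{(q-1)\one}f_{(q-1)\one}$.

Now let $\phi\in K'\otimes\tilde R_{qj}$ have image $\bar\phi\in\tilde E$. The only monomial of
$\theta(f_q)$ that divides $w^{(q-1)\one}$ is the leading one, so $[f_q\phi]=c_q\bar\phi$. Since
$(T^e\otimes T^e)(f_q\phi)\in K'\otimes\tilde R_{j+\kappa}$, the proposition follows.
\end{proof}

\section{Adjunction}\label{adjunction}

Choose a field $E_1$ among the factors of $\tilde E$. It is Galois over $E$, of
degree prime to $p$. Let $\cR_l$ be the space of $f\in E$ such that $f\omega^l$ is
regular along every divisorial valuation of $E_1/K'$. Since $X$ is smooth
and projective, $B_l\subseteq\cR_l$.

Let $\xi$ be a divisorial valuation of $E/K'$, with ramification index $e(\xi)$ in
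$E_1$. The extension is tame, so $f\omega^l$ is regular above $\xi$ if and only if
\begin{equation}\label{tame}
\ord_\xi(f\omega^l)+l\ge l/e(\xi).
\end{equation}

\subsection{Extension of forms}

We treat two ground fields at once. Either $K''=K'$ and $\kappa''=\kappa$, or
$$K''=K'(h_1,\dots,h_{v-1}),\qquad\kappa''=\kappa+(v-1)m,$$
where the $h_i=\sigma_i/\sigma_0$ are algebraically independent and $\sigma_i\in B_m$. Define
$\cR''_l$ as $\cR_l$, using only the valuations that are trivial on $K''$.

\begin{lem}\label{ext}
Let $s,s'\in\cR''_l$ be non-zero. There is a $j_0$ such that, for all sufficiently
divisible $N$, the element $(s/s')^N$ is a quotient of two elements of the span
$K''B_{j_0+Nl\kappa''}$.
\end{lem}

\begin{proof}
Let $V_j$ be the $K''$-span of the elements of $\tilde B_j$ that vanish in all
factors of $\tilde E$ other than $E_1$. Summing over $G$ shows that the trace
of $E_1/E$ maps $V_j$ into $K''B_j$.

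By Proposition \ref{stable}, $T^e(c_qV_{qj})\subseteq V_{j+\kappa''}$. In the second case
this holds after multiplying $c_q$ by $\sigma_0^{(v-1)q}$. Indeed, $K''$ is spanned
over $K''^q$ by the elements $ah^u$ with $a\in K'$ and $u_i<q$, and
$\sigma_0^{(v-1)q}h^u\in B_{(v-1)mq}$.

By $(\mathrm R_n)$ there is a regular projective model $Y$ of $E_1/K''$ on which
$\dv c_q=q\Lambda+O(1)$, where $\Lambda$ is $\mathbb Q$-principal with snc support. Put
$M=K_Y-\lfloor\Lambda\rfloor$, and take $L_0$ from Lemma \ref{surj}. If $L-L_0$ is nef and
$b\in E_1^\times$, then
\begin{equation}\label{step}
bH^0(L)\subseteq V_j\quad\Longrightarrow\quad bH^0(L+M)\subseteq V_{j+\kappa''}.
\end{equation}
Indeed, for a fixed $D\ge0$ and all large $q$,
$$
c_qV_{qj}\supseteq c_qb^qH^0(qL)\supseteq b^qH^0(K_Y+qL-\lceil q\Lambda\rceil-D),
$$
and Lemma \ref{surj} applies.

Replace $s$ and $s'$ by powers, so that $l\Lambda=\dv\gamma$ with $\gamma\in E_1^\times$. Then
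$\gamma s,\gamma s'\in H^0(lM)$. Choose $A$ so that $A+rM-L_0$ is nef for $0\le r<l$, and so
that $H^0(A)$ spans $E_1$ over $E$. Choose $b\ne0$ and $j_0$ with
$bH^0(A)\subseteq V_{j_0}$. Applying \eqref{step} $l$ times gives
$$b\gamma sH^0(A)\subseteq bH^0(A+lM)\subseteq V_{j_0+l\kappa''}.$$
Repeating this, we get $b(\gamma s)^NH^0(A)\subseteq V_{j_0+Nl\kappa''}$, and likewise for
$s'$. Pick $f\in H^0(A)$ such that $b\gamma^Nf$ has non-zero trace $\tau\in E$. Then
$\tau s^N$ and $\tau s'^N$ lie in $K''B_{j_0+Nl\kappa''}$.
\end{proof}

\begin{prop}\label{small}
If there are $v$ algebraically independent quotients of elements of $\cR_l$,
then $l\ge m/C\kappa$.
\end{prop}

\begin{proof}
Call these quotients $h_1,\dots,h_v$. By Lemma \ref{ext} with $K''=K'$, and by
\eqref{deg},
$$N^v\le[E:K'(h_1^N,\dots,h_v^N)]\le C\bigl((j_0+Nl\kappa)/m\bigr)^v .$$
Now let $N\to\infty$.
\end{proof}

\subsection{The branch locus}

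\begin{prop}\label{branch}
There is a form of degree at most $C$, not vanishing on $Z$, that vanishes on
every prime divisor of the normalization of $Z$ which ramifies in $E_1$.
\end{prop}

\begin{proof}
Choose a finite linear projection $(\sigma_0:\dots:\sigma_v):Z\to\PP^v$. Let
$\Sigma\subseteq\PP^v$ be the union of the images of the ramified divisors. Choose the
coordinates so that $(0:\dots:0:1)\notin\Sigma$. Let $K''$ be the second field above,
and let $\Gamma$ be the regular projective curve over $K''$ with function field $E$.
Put $\Delta=\sum(1-1/e(P))P$ on $\Gamma$. Then $\deg\Sigma\le2\deg\Delta$. Also
$\deg K_\Gamma\ge-2h^0(\cO_\Gamma)\ge-2\deg Z$. It therefore suffices to bound
$\delta=\deg(K_\Gamma+\Delta)$ from above, and we may assume $\delta>0$.

For divisible $l$ we have $\cR''_l=H^0(l(K_\Gamma+\Delta))$, by \eqref{tame}. For large
$l$ this space contains $s,s'$ such that $s/s'$ has degree $l\delta$ on $\Gamma$.

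A quotient of two elements of $K''B_J$ has degree at most that of the
moving part of $B_J$ on $\Gamma$. This is the degree of the quotient of two general
elements of $B_J$, so it is at most $CJ/m$ by \eqref{deg}. Lemma \ref{ext} now
gives $Nl\delta\le C(j_0+Nl\kappa'')/m$. Hence $\delta\le C\kappa''/m\le C$.
\end{proof}

\section{Bounded families}\label{families}

\subsection{Lifting from the special fibre}

\begin{lem}\label{lift}
Let $\fo$ be a discrete valuation ring, essentially of finite type over an
infinite field $K$ with $[K:K^p]<\infty$. Let $\cY$ be flat and projective over $\fo$,
with regular integral special fibre $Y$. Let $\cB$ be a $\mathbb Q$-divisor with
coefficients in $[0,1)$, whose components restrict to disjoint regular
prime divisors on $Y$. If $K_\cY+\cB$ is big on $Y$, then it is big on the generic
fibre.
\end{lem}

\begin{proof}
Put $B=\cB|_Y$. Choose $l$ such that $lB$ is integral and $U=H^0(Y,l(K_Y+B))$
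defines a birational map. Remove from $lB$ its common part with the fixed
divisor of $U$, and decrease $\cB$ accordingly. Then $U$ has a basis of
sections that vanish along no component of $B$.

Write $l\cB=\cB_1+\dots+\cB_l$ with each $\cB_r$ reduced or zero, and extend the indices
periodically. For an ample divisor $A$ put
$$
\cL_j=A+\sum_{r=1}^j(K_\cY+\cB_r),\qquad L_j=\cL_j|_Y .
$$
Let $V_j$ be the image of $H^0(\cY,\cL_j)$ in $H^0(Y,L_j)$. Take $A$ so ample that
$V_0=H^0(Y,L_0)$, and that Lemma \ref{surj} applies to $L=L_r$ and
$\Theta=\cB_{r+1}|_Y$ for $0\le r<l$. We claim that
$$bH^0(L_r)\subseteq V_{Nl+r}$$
for $0\le r\le l$ and every product $b$ of $N$ basis elements of $U$. Since
$UH^0(L_0)\subseteq H^0(L_l)$, it suffices to pass from $r$ to $r+1$. Put $\cL=\cL_{Nl+r}$.

Let $\Xi$ consist of the generic points of $Y$ and of the components of $B$. The
linear system of $\cL$ embeds the open set $\{b\ne0\}$ of $Y$, which contains $\Xi$.
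So it is free and quasi-finite near $\Xi$. Take the normalized blow-up of its
base ideal, and then the Stein factorization. The resulting birational map is
an isomorphism near $\Xi$. Hence some multiple of $\cL$ has a section whose
non-vanishing locus is affine and contains $\Xi$. It follows that for some $c$
there is a section $\eta$ of $K_\cY+\cB_{r+1}+c\cL$ that vanishes at no point of $\Xi$.

Let $t$ be a uniformizer of $\fo$. The map $\phi\mapsto T^e(t^{q-1}\phi)$ sends sections
of $K_\cY+\cB_{r+1}+q\cL$ to sections of $K_\cY+\cB_{r+1}+\cL$, and it restricts to the
trace on $Y$. Apply it to $\eta$ times products of $q-c$ sections of $\cL$. For
large $q$, we find that $V_{Nl+r+1}$ contains
$$bT^e\bigl(H^0(K_Y+\Theta+qL_r-D)\bigr),$$
where $D\ge0$ is fixed and has no component in $\Theta$. Lemma \ref{surj} now gives
the claim.

Thus $\dim V_{Nl}\ge\dim U^N$, which grows like $N^{\dim Y}$. On the generic fibre
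$h^0(\cL_{Nl})\ge\dim V_{Nl}$, and the lemma follows.
\end{proof}

\subsection{Passing to the limit}

We now restore the index $i$ of the sequence. Fix a non-principal
ultrafilter, and let ``almost all'' refer to it. The next proposition plays
the role of the descending chain condition in \cite{HMX}.

\begin{prop}\label{limit}
There is an $l$ such that, for almost all $i$, the quotients of elements of
$\cR_{l}$ generate $E$ over $K'$.
\end{prop}

\begin{proof}
\emph{A common resolution.} We use the bounds of van den Dries and Schmidt
\cite[\S2]{DS}. They state that the minimal primes of an ideal generated in
bounded degree are generated in bounded degree, and that primality of such
an ideal is a first order condition.

The variety $Z_i$ has bounded degree. So it is a component of an intersection of
hypersurfaces of bounded degree, namely cones over its projections. Hence
the $Z_i$ define a variety $Z_\infty$ over the ultraproduct $K_\infty$ of the fields
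$K'_i$. The forms of Proposition \ref{branch} define a form that does not
vanish on $Z_\infty$. The field $K_\infty$ has the $p$-basis $t_1,\dots,t_n$. By
$(\mathrm R_n)$, choose a regular model $Y_\infty\to Z_\infty$ with an snc divisor $D_\infty$
containing the exceptional locus and the zeros of this form.

A stratum is an irreducible component of an intersection of components of
$D_\infty$. Spread $Y_\infty\to Z_\infty$, $D_\infty$ and its strata out to flat projective
families over $T=\operatorname{Spec}A$, where $A\subseteq K_\infty$ is a finitely generated
smooth $\F_p$-algebra. We may assume that the fibres of the total family are
Gorenstein.

For almost all $i$ we get a homomorphism $A\to K'_i$, and hence a fibre
$(Y_i,D_i)$ mapping birationally to $Z_i$. Integrality passes to almost all $i$
by \cite{DS}. So does regularity, by Zariski's Jacobian criterion, applied
with the derivations $\partial/\partial t_j$ included. Thus $Y_i$ is regular, $D_i$ is snc,
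and its strata correspond to those of $D_\infty$. The extension $E_1/E$ is
unramified outside $D_i$.

\emph{Inertia.} Consider a stratum of codimension $r$. A primitive vector
$u\in\Z_{>0}^r$ defines a monomial divisorial valuation, along which $D_i$ has order
$|u|$. By purity and Abhyankar's lemma \cite{GM}, there is a subgroup
$\Pi_i\subseteq\Z^r$ of finite index such that the ramification index $e_i(u)$ is the
order of $u$ in $\Z^r/\Pi_i$.

Let $\Pi_\infty$ be the group of vectors that lie in almost all $\Pi_i$. It is finitely
generated, so $\Pi_\infty\subseteq\Pi_i$ for almost all $i$. Fix an index, called $0$, for which
this holds at all strata and for which the conclusions of the previous step
hold. Then for each $u$
\begin{equation}\label{inertia}
e_i(u)\ge e_0(u)\qquad\text{for almost all }i.
\end{equation}
For otherwise $Nu\in\Pi_\infty\subseteq\Pi_0$ for some $0<N<e_0(u)$.

\emph{A common boundary.} Work first with the index $0$. Choose a divisor $H_0$ on
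$Y_0$ such that $H_0$ and $H_0-D_0$ are very ample. Since $B_j\subseteq\cR_j$, there are $l_0$
and $b\ne0$ with $bH^0(H_0)\subseteq\cR_{l_0}$. By \eqref{tame}, the corresponding forms are
sections of $l_0(K_{Y_0}+D_0)$. Those coming from $H^0(H_0-D_0)$ vanish along $D_0$
as such sections. Hence these forms $\phi$ satisfy, for all $u$,
\begin{equation}\label{room}
\ord_u\phi+l_0\ge\max\{l_0/e_0(u),\,|u|\}.
\end{equation}

Blow up strata successively over $T$ until every $u$ with $|u|<2l_0$ is a divisor.
Call the new fibres $Y'_i$. Let $\Delta'$ be the boundary that gives the divisor $u$ the
coefficient
$$
1-\max\{1/e_0(u),\,|u|/l_0\}\quad\text{if }|u|<l_0,
$$
and gives all other divisors the coefficient $0$. Its components are disjoint.
Indeed, if $u$ and $u'$ met, then $u+u'$ would not be a divisor on $Y'_i$, although
$|u+u'|<2l_0$. By \eqref{room}, $K_{Y'_0}+\Delta'$ is big.

For almost all $i$, \eqref{inertia} holds at the finitely many components of $\Delta'$.
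Every other divisorial valuation has log discrepancy at least $1$ for
$(Y'_i,\Delta')$. So \eqref{tame} gives, for all divisible $l$,
\begin{equation}\label{inside}
H^0\bigl(Y'_i,l(K_{Y'_i}+\Delta')\bigr)\subseteq\cR_l .
\end{equation}

\emph{Semicontinuity.} The index $0$ defines a rational point of the smooth
$K'_0$-scheme $T_{K'_0}\times\mathbb A^1$. Blow it up, and let $\fo$ be the local ring at the
generic point of the exceptional divisor. The residue field of $\fo$ is purely
transcendental over $K'_0$. So the pull-back of our family to $\fo$ satisfies the
hypotheses of Lemma \ref{lift}. Since $\operatorname{Spec}\fo$ dominates $T$, the divisor
$K+\Delta'$ is big on the generic fibre over $T$.

Let $H$ be the pull-back of $\cO_{\PP^{n+1}}(1)$. For some divisible $l$, the divisor
$l(K+\Delta')-H$ has a non-zero section on the generic fibre. By upper
semicontinuity it has one on every fibre. By \eqref{inside}, the affine
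coordinates of $Z_i$ are then quotients of elements of $\cR_l$.
\end{proof}

\subsection{The Hurwitz bound}\label{final}

\begin{thm}
Let $p$ be a prime. Suppose that $n\le3$, or more generally that $(\mathrm R_n)$ holds in
characteristic $p$. Then there is an integer $r=r(n,p)$ with the following
property.

Let $X$ be a smooth projective $n$-fold of general type over an algebraically
closed field $k$ of characteristic $p$. Let $G$ be a finite group of birational
automorphisms of $X$, of order prime to $p$. Then for every $m\ge r$ the quotients
of elements of $H^0(X,\omega_X^m)^G$ generate $k(X)^G$, and
$$
|G|\le r^n\vol(K_X).
$$
\end{thm}

\begin{proof}
Suppose that there is a sequence as in \S\ref{seq}. Proposition \ref{limit} gives
a fixed $l$ to which Proposition \ref{small} applies for almost all indices.
Then $l\ge m/C\kappa$, which is impossible because $\kappa/m\to0$.

Hence $\alpha_n$ is bounded below in terms of $n$ and $p$, and Proposition \ref{bir}
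gives $r$. The rational map defined by $H^0(X,\omega_X^r)^G$ has degree $|G|$ onto its
$n$-dimensional image. Therefore $|G|\le\vol(rK_X)=r^n\vol(K_X)$.
\end{proof}

\begin{thebibliography}{HMX}
\bibitem[Al]{Al} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[AI]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[CP1]{CP1} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).
\bibitem[CP2]{CP2} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic II}, J. Algebra 321 (2009).
\bibitem[DS]{DS} L.~van den Dries and K.~Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).
\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
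\bibitem[Ek]{Ek} T.~Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES 67 (1988).
\bibitem[Fu]{Fu} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[FL]{FL} M.~Fulger and V.~Lozovanu, \emph{Infinitesimal successive minima, partial jets and convex geometry}, arXiv:2503.11042.
\bibitem[GM]{GM} A.~Grothendieck and J.~P.~Murre, \emph{The tame fundamental group of a formal neighbourhood of a divisor with normal crossings on a scheme}, Lecture Notes in Math. 208 (1971).
\bibitem[HM]{HM} C.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. 166 (2006).
\bibitem[HMX]{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).
\bibitem[Kr]{Kr} H.~Kraft, \emph{Inseparable K\"orpererweiterungen}, Comment. Math. Helv. 45 (1970).
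\bibitem[La]{La} N.~Lauritzen, \emph{Embeddings of homogeneous spaces in prime characteristics}, Amer. J. Math. 118 (1996).
\bibitem[LM]{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem[MS]{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).
\bibitem[Pa]{Pa} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007).
\bibitem[PS]{PS} A.~Perry and S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in arXiv:2612.50916.
\bibitem[Sc]{Sc} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014).
\bibitem[Si]{Si} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[Ta]{Ta} S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. 165 (2006).
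\bibitem[Ts]{Ts} H.~Tsuji, \emph{Pluricanonical systems of projective varieties of general type II}, Osaka J. Math. 44 (2007).
\bibitem[Xi]{Xi} G.~Xiao, \emph{Bound of automorphisms of surfaces of general type I}, Ann. of Math. 139 (1994).
\bibitem[ZL]{ZL} L.~Zhang, \emph{Frobenius stable pluricanonical systems on threefolds of general type in positive characteristic}, arXiv:2010.08897.
\bibitem[ZY]{ZY} Y.~Zhang, \emph{Pluri-canonical maps of varieties of maximal Albanese dimension in positive characteristic}, arXiv:1203.1360.
\end{thebibliography}

\end{document}
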